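\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\ab}{\mathbf a}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\en}{\mathsf e}
\newcommand{\nn}{\mathfrak n}
\newcommand{\Egs}{E_{\rm g.st}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\Err}{Err}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[The flux lattice in a superconducting plate]{The triangular flux lattice for the three dimensional Ginzburg-Landau functional\\
{\small Plates of any material and any thickness in a weak field}}
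\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ginzburg-Landau functional, crystallization, Pearl vortices, intermediate state, thermodynamic limits}

\begin{document}
\begin{abstract}
We study the full three dimensional Ginzburg-Landau functional on a wide plate in a weak perpendicular magnetic field $h$. The thickness of the plate and the Ginzburg-Landau parameter are fixed and arbitrary. We determine the terms of order $h$ and $h^{3/2}$ in the ground state energy. We prove that, as $h\to0$, the flux crosses the plate in spots which carry the same number of quanta and locally form a triangular lattice. This includes type I materials, where the spots in a thick plate carry many quanta. The proof extracts the Coulomb repulsion of the spots from the functional, with no information on their shape, and then uses the recent sharp Fourier bounds for the triangular lattice.
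\end{abstract}
\maketitle

\section{Introduction and main results}
\subsection{Introduction}
Abrikosov \cite{Ab} predicted that a magnetic field enters a type II superconductor as a lattice of vortices. For the three dimensional Ginzburg-Landau functional, most rigorous work on this phase concerns the limit of a large Ginzburg-Landau parameter $\kappa$. Fournais and Kachmar \cite{FK} showed that, for fields comparable with the second critical field, the leading order of the energy is given by a two dimensional problem. Lower fields are treated in \cite{BJOS,Ro}. These results describe averaged quantities or the onset of vortices. They do not say how the vortices are arranged.

In two dimensions much more is now known. Sandier and Serfaty \cite{SS} reduced the question, for large $\kappa$ and fields well below the second critical field, to the minimization of a Coulomb energy of points. That problem is settled by the universal optimality of the triangular lattice, conjectured in \cite{CK} and obtained in \cite{OA1,OA2}; see \cite{PS} for the implication and \cite{FP,MS1,MS2} for uniqueness. The same Fourier bounds determine the Abrikosov constant, which governs the energy in \cite{FK} near the second critical field \cite{DS,Ch}. In all these results the lattice solves a planar limiting problem.

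Flux patterns are usually observed in a plate perpendicular to the field, and there the problem is not planar. Pearl \cite{Pe} found that distant vortices in a film repel each other through the field \emph{outside} the sample, with an energy inversely proportional to their distance. This force is also present in type I materials ($\kappa<1/\sqrt2$), whose vortices attract each other in the planar model. It led to the prediction that plates of either type carry a triangular lattice in weak fields, made of single vortices or of larger flux spots; see \cite{Ti,La,FH,GT} and the computations in \cite{Br}. The rigorous results on plates concern limits of vanishing thickness \cite{CDG,ABG}, or scaling laws and branched transport limits for thick type I plates \cite{CCKO,COS,CGOS}. To our knowledge, none of them determines the arrangement of the flux.

Here we prove the prediction for every material and every thickness, starting from the full functional. We assume no periodicity or symmetry. As far as we know, this is the first derivation of a flux lattice from the three dimensional functional at fixed $\kappa$, and the first for the intermediate state of a type I superconductor.

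\subsection{The functional and main results}
Fix $\kappa>0$, $d>0$ and a bounded, simply connected domain $\omega\subset\R^2$ with smooth boundary. Put
$$I=(-d/2,d/2)\,,\qquad S=\R^2\times I\,,\qquad \Omega=L\omega\times I\,.$$
The energy of the plate $\Omega$ in the applied field $h\beta$, where $h>0$ and $\beta=(0,0,1)$, is
\begin{equation}\label{eq-G}
\mathcal G(\psi,\ab)=\int_\Omega\Big(|(\nabla-i\ab)\psi|^2+\frac{\kappa^2}2(1-|\psi|^2)^2\Big)dx+\int_{\R^3}|\curl\ab-h\beta|^2\,dx\,.
\end{equation}
Here $\psi\in H^1(\Omega;\C)$ and $\ab-\frac h2(-x_2,x_1,0)\in\dot H^1(\R^3)$. Up to the constant $\kappa^2|\Omega|/2$, this is the functional of \cite{FK}, with $h=\kappa H$ and $\ab=\kappa H\mathbf A$. We write $B=\curl\ab$ and denote the infimum of $\mathcal G$ by $\Egs(h,L)$.

A single flux spot is described by the energy of the infinite plate without applied field,
\begin{equation}\label{eq-F}
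\mathcal F(\psi,\ab)=\int_S\Big(|(\nabla-i\ab)\psi|^2+\frac{\kappa^2}2(1-|\psi|^2)^2\Big)dx+\int_{\R^3}|\curl\ab|^2\,dx\,,
\end{equation}
where $\psi\in H^1_{\rm loc}(\overline S)$ and $\ab\in\dot H^1(\R^3)$. Let $\phi_0\in C_c^\infty(\R^2)$ equal $1$ for $|x|\le1$ and $0$ for $|x|\ge2$. If $\mathcal F(\psi,\ab)<\infty$, then the \emph{flux number}
\begin{equation}\label{eq-n}
n(\psi,\ab)=\lim_{R\to\infty}\frac1{2\pi d}\int_S\phi_0(x_\bot/R)\,B_3\,dx
\end{equation}
exists and is an integer (see Section~\ref{sec-3D}). The least energy per flux quantum is
\begin{equation}\label{eq-estar}
e_*=\inf\Big\{\frac{\mathcal F(\psi,\ab)}{n(\psi,\ab)}~:~\mathcal F(\psi,\ab)<\infty\,,\ n(\psi,\ab)\ge1\Big\}\,.
\end{equation}
We call a minimizer of \eqref{eq-estar} an \emph{optimal spot}, and we denote by $\mathcal N$ the set of flux numbers of optimal spots.

\begin{thm}\label{thm-spot}
For all $\kappa>0$ and $d>0$, we have $0<e_*<\infty$, and the set $\mathcal N$ is non-empty and finite.
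\end{thm}

Let $n_*=\max\mathcal N$. Let $\Lambda\subset\R^2$ be the triangular lattice with cell of area $1$, and put
\begin{equation}\label{eq-w}
w_M=\sum_{\lambda\in\Lambda\setminus\{0\}}\frac{e^{-|\lambda|/M}}{|\lambda|}-2\pi M\,,\qquad w_\triangle=\lim_{M\to\infty}w_M\,.
\end{equation}
The number $w_\triangle=-3.92103\ldots$ is the Madelung constant of $\Lambda$, see \cite{BM}.

\begin{thm}\label{thm-energy}
For all $\kappa>0$ and $d>0$, as $h\to0$ and uniformly in $L\ge h^{-3}$,
\begin{equation}\label{eq-main}
\frac{\Egs(h,L)}{L^2|\omega|}=\frac{e_*}{2\pi}\,h+w_\triangle\sqrt{\frac{2n_*}{\pi}}\;h^{3/2}+o(h^{3/2})\,.
\end{equation}
\end{thm}

The second term selects the flux pattern. Its natural length is
$$\ell=\sqrt{2\pi n_*/h}\,.$$

\begin{thm}\label{thm-lattice}
Let $\kappa>0$, $d>0$, $h\to0$ and $L\ge h^{-3}$. Let $(\psi,\ab)$ be minimizers of $\mathcal G$ or, more generally, configurations with $|\psi|\le1$ and $\mathcal G(\psi,\ab)\le\Egs(h,L)+o(h^{3/2}L^2)$. Fix $T>0$ and $\varepsilon>0$. For every $y\in L\omega$ outside a set of area $o(L^2)$, there is an image $\Lambda_y$ of $\Lambda$ under a rigid motion with the following properties.
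\begin{enumerate}
\item For all $\phi\in C^1_c(\{|x|<T\})$,
$$\bigg|\frac1d\int_\Omega\phi\Big(\frac{x_\bot-y}\ell\Big)B_3\,dx-2\pi n_*\sum_{\lambda\in\Lambda_y}\phi(\lambda)\bigg|\le\varepsilon\|\nabla\phi\|_\infty\,.$$
\item If $U=\{x\in\Omega:\ |x_\bot-y|\le T\ell,\ \dist(x_\bot,y+\ell\Lambda_y)\ge\varepsilon\ell\}$, then
$$\int_U\Big(|(\nabla-i\ab)\psi|^2+\frac{\kappa^2}2(1-|\psi|^2)^2+|B|^2\Big)dx\le\varepsilon\,.$$
\end{enumerate}
\end{thm}

\begin{rem}
Optimal spots need not be unique, symmetric or non-degenerate. If $\mathcal N$ has several elements, Theorem~\ref{thm-lattice} says that the largest one is selected and that mixtures are excluded.
\end{rem}

\begin{rem}
If $\kappa<1/\sqrt2$ and $d\ge1$, then $n_*\ge c(\kappa)\sqrt d$ (Proposition~\ref{prop-typeI}). So the multiplicity of the lattice changes infinitely often as a type I plate thickens. One expects $n_*=1$ for thin plates and for type II materials. We do not prove this.
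\end{rem}

\begin{rem}
Theorem~\ref{thm-lattice} is asymptotic and local. It does not give exact periodicity at fixed $h$, or one orientation for the whole plate. It says nothing about fields of intermediate strength.
\end{rem}

The main difficulty is the precision required. Each spot has an energy of order $1$, given by a nonlinear problem that we cannot solve, whereas the arrangement contributes only $\ell^{-1}$ per spot. We cut an arbitrary configuration along random vertical planes into pieces of integer flux whose magnetic fields add up exactly to the original one. For pieces of size $R$, the average error is $O(R^{-1})$ per unit of energy. Taking $R=M\ell$ with $M$ large leaves pieces with boundedly many spots, which can be analyzed by compactness.

Random decompositions of Coulomb systems go back to \cite{CLY,GS}, and Frank, Killip and Nam \cite{FKN} bounded the size of liquid drops by averaging over cuts. The closest result in spirit is the low density expansion for the liquid drop model by Frank, Lewin and Seiringer \cite{FLS}. In our problem the charge has no sign, it is quantized, and it is accompanied by screening currents of long range. These currents produce a logarithmic loss, which we remove by an argument over all scales. The passage to a stationary limit follows the idea of \cite{SS}. The optimality of $\Lambda$ enters only through Theorem~\ref{thm-OA}, which we quote from the preprints \cite{OA1,OA2}.

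Section~\ref{sec-LE} treats the limiting energies and constructs the pieces. Section~\ref{sec-ap} estimates the error of the random decomposition. Section~\ref{sec-est} gives energy estimates for finitely many spots and for the bounded plate. The three theorems are proved in Section~\ref{sec-proofs}. Section~\ref{sec-add} concerns thick type I plates.

\medskip
\paragraph{\it Remark on notation:}
\begin{itemize}
\item We write $x=(x_\bot,x_3)\in\R^2\times\R$, and regard functions of $x_\bot$ as functions on $S$.
\item Unless stated otherwise, constants $C$ depend only on $\kappa$, $d$ and $\omega$.
\item The Fourier transform is $\widehat f(k)=\int_{\R^2}e^{-ik\cdot x}f(x)\,dx$, and $[t]_+=\max(t,0)$.
\item $N=L^2|\omega|/\ell^2$ is the expected number of spots. Formula \eqref{eq-main} is equivalent to
\begin{equation}\label{eq-main'}
\Egs(h,L)=N\Big(e_*n_*+\frac{4\pi n_*^2}{\ell}\big(w_\triangle+o(1)\big)\Big)\,.
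\end{equation}
\end{itemize}

\section{The limiting energies}\label{sec-LE}

\subsection{Two-dimensional limiting energy}
We use the following theorem without proof.

\begin{thm}[\cite{OA1,OA2}]\label{thm-OA}
For every $t>0$ there is a real radial Schwartz function $f$ on $\R^2$ such that $f(x)\le e^{-\pi t|x|^2}$ and $\widehat f\ge0$. The first inequality is an equality on $\Lambda\setminus\{0\}$, and $\widehat f$ vanishes at the non-zero points of the reciprocal lattice.
\end{thm}

Poisson summation gives
\begin{equation}\label{eq-poisson}
\widehat f(0)-f(0)=\sum_{\lambda\ne0}e^{-\pi t|\lambda|^2}\,.
\end{equation}
Moreover $f(0)>0$, because $\widehat f\ge0$ and $f\not\equiv0$.

Fix $\vartheta\in C_c^\infty(\R^2)$ with $\vartheta\ge0$ and $\sum_{\lambda\in\Lambda}\vartheta(\cdot-\lambda)=1$. Then $\int\vartheta=1$. Put
$$I_\lambda=\iint_{x\ne y}\frac{(\delta_0-\vartheta)(dx)\,\big(\delta_\lambda-\vartheta(\cdot-\lambda)\big)(dy)}{|x-y|}\,.$$

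\begin{lem}\label{lem-madelung}
The limit in \eqref{eq-w} exists, and $w_\triangle=\sum_{\lambda\in\Lambda}I_\lambda$.
\end{lem}
\begin{proof}
Define $I^M_\lambda$ in the same way with the kernel $e^{-|x|/M}/|x|$, whose integral is $2\pi M$. Expanding the product gives $\sum_\lambda I_\lambda^M=w_M$. Both factors have mass zero, so $|I^M_\lambda|\le C(1+|\lambda|)^{-3}$ uniformly in $M\ge1$. Dominated convergence finishes the proof.
\end{proof}

The next proposition is the linear programming bound of \cite{CK}, applied to unequal charges. Related uniqueness statements are in \cite{FP,MS1}.

\begin{prop}\label{prop-2D}
Let $\nu=\sum_iq_i\delta_{x_i}$ be a stationary random measure on $\R^2$ of intensity $1$, where the points $x_i$ are distinct and locally finite and $0<q_i\le1$. Put
$$W_M(\nu)=\EE\sum_{x_i\in[0,1)^2}\ \sum_{j\ne i}q_iq_j\frac{e^{-|x_i-x_j|/M}}{|x_i-x_j|}-2\pi M\,.$$
Then $W_M(\nu)\ge w_M$. If $\liminf_{M\to\infty}W_M(\nu)\le w_\triangle$, then $\nu$ is almost surely the counting measure of an image of $\Lambda$ under a rigid motion.
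\end{prop}
\begin{proof}
Define a measure $\gamma$ by $\int f\,d\gamma=\EE\sum_{x_i\in[0,1)^2}\sum_jq_iq_jf(x_j-x_i)$. Since $q_i^2\le q_i$, we have $\gamma(\{0\})\le1$. We may assume that $W_M(\nu)<\infty$ for some $M$, so $\gamma$ is locally finite. The covariance measure $\gamma-dx$ is positive definite. Hence $\int f\,d\gamma\ge\widehat f(0)$ for the function of Theorem~\ref{thm-OA}. By \eqref{eq-poisson},
$$\Delta(t):=\int_{x\ne0}e^{-\pi t|x|^2}d\gamma-\sum_{\lambda\ne0}e^{-\pi t|\lambda|^2}\ \ge\ f(0)\big(1-\gamma(\{0\})\big)\ \ge\ 0\,.$$
Writing $e^{-r/M}/r$ as a mixture of Gaussians, we get
$$W_M(\nu)-w_M=\int_0^\infty\Delta(t)\,e^{-1/(4\pi tM^2)}\,t^{-1/2}\,dt\,.$$
The right side is non-negative and non-decreasing in $M$.

Under the additional assumption it follows that $\Delta(t)=0$ for almost every $t$. Thus $\gamma(\{0\})=1$, and all $q_i$ equal $1$ almost surely. By uniqueness of the Laplace transform, $|x|$ has the same distribution under $\gamma$ as under $\sum_\lambda\delta_\lambda$. Let $a$ be the minimal distance in $\Lambda$. Then no two points of $\nu$ are closer than $a$, and a point has on average six neighbors at distance $a$. Six is the largest possible number, so almost surely every point has six such neighbors. They form a regular hexagon. The support of $\nu$ is therefore empty or a copy of $\Lambda$. Since the intensity is $1$, it is almost surely not empty.
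\end{proof}

\subsection{Three-dimensional limiting energy}\label{sec-3D}
A \emph{state} is a pair $\Psi=(\psi,\ab)\in H^1_{\rm loc}(\overline S)\times L^2_{\rm loc}(\overline S)$ such that $|\psi|\le1$ and
$$m(\Psi)=\int_S\en\,dx<\infty\,,\qquad \en=|(\nabla-i\ab)\psi|^2+\frac{\kappa^2}2(1-|\psi|^2)^2+|B|^2\,.$$
As $B$ is divergence free, $B_3$ has traces $\sigma^\pm\in H^{-1/2}(\R^2)$ on the faces $x_3=\pm d/2$. For such pairs $\sigma=(\sigma^+,\sigma^-)$ and for $0<s\le\infty$, put
$$D_s(\sigma,\tau)=\sum_\pm\iint\frac{e^{-|x-y|/s}}{2\pi|x-y|}\,\sigma^\pm(x)\tau^\pm(y)\,dx\,dy
=\sum_\pm\int\frac{\widehat{\sigma^\pm}\,\overline{\widehat{\tau^\pm}}}{\sqrt{|k|^2+s^{-2}}}\,\frac{dk}{(2\pi)^2}\,.$$
We write $D_s(\sigma)=D_s(\sigma,\sigma)$, $D=D_\infty$ and $D^s=D-D_s$. All these forms are non-negative. A single function in an argument of $D_s$ is placed on both faces. We set
$$F_s(\Psi)=m(\Psi)+D_s(\sigma)\,,\qquad F=F_\infty\,.$$

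The least value of $\int_{\R^3\setminus S}|B|^2$ over the divergence free extensions of $B$ is $D(\sigma)$. It is attained by gradients of harmonic functions. This extension is the curl of a field in $\dot H^1(\R^3)$, which differs from $\ab$ by a gradient in $S$. Also, replacing $\psi$ by $\psi/\max(1,|\psi|)$ does not increase $\mathcal F$. So \eqref{eq-estar} is the same problem as minimizing $F/n$ over states.

For $c\in\Z^2$, put
$$K_c=c+(-\tfrac12,\tfrac12)^2,\quad T_c=c+(-\tfrac34,\tfrac34)^2,\quad m_c=\int_{K_c\times I}\en\,dx\,,\quad p_c=\Big(\sum_{|c'-c|_\infty\le1}m_{c'}\Big)^{1/2}.$$
If $A\subset\Z^2$, then $\partial A$ is the set of $c\in A$ with $|c-c'|_\infty=1$ for some $c'\notin A$.

\begin{lem}\label{lem-piece}
Let $\Psi$ be a state. There are integers $n_c$ and divergence free fields $B_c$, supported over $T_c$, such that
\begin{equation}\label{eq-Bc}
B=\sum_cB_c\,,\qquad\|B_c\|_{L^2(S)}\le Cp_c\,,\qquad\int_S(B_c)_3\,dx=2\pi d\,n_c\,.
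\end{equation}
For every finite set $A\subset\Z^2$ there is a state $\Psi_A$ with magnetic field $\sum_{c\in A}B_c$ and with the following properties.
\begin{enumerate}
\item $\Psi_A$ is gauge equivalent to $\Psi$ over $K_c$ if $c\in A\setminus\partial A$. Its energy density vanishes outside $\bigcup_{c\in A}T_c\times I$.
\item $m(\Psi_A)\le\sum_{c\in A}m_c+C\sum_{c\in\partial A}p_c^2$.
\end{enumerate}
\end{lem}
\begin{proof}
{\it Step 1.} We construct a phase on the system of walls
$$\Sigma=\{x\in S~:~|x_\bot-c|_\infty>1/4\ \text{ for all }c\in\Z^2\}\,.$$
For $z\in(\Z+\frac12)^2$, let $U_z=(z+(-1,1)^2)\times I$ and $\mu_z=\int_{U_z}\en$. In the box $U_z$ we can write $\ab=\nabla\phi_z+\ab_z$, with $\phi_z\in H^1(U_z)$ and $\|\ab_z\|_2\le C\|B\|_{L^2(U_z)}$. Then $\|\nabla(e^{-i\phi_z}\psi)\|_2^2\le C\mu_z$. By the Poincar\'e inequality and the potential term of $\en$, the additive constant in $\phi_z$ can be chosen so that
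$$\|\psi-e^{i\phi_z}\|^2_{L^2(U_z)}\le C\mu_z\,.$$
If $|z-z'|=1$, the function $g=\phi_{z'}-\phi_z$ satisfies $\|\nabla g\|_2^2+\|e^{ig}-1\|_2^2\le C(\mu_z+\mu_{z'})$ in $U_z\cap U_{z'}$. By the Poincar\'e inequality again, there is $j\in\Z$ with $\|g-2\pi j\|^2_{H^1}\le C(\mu_z+\mu_{z'})$.

The cross section of $\Sigma$ consists of the squares $z+[-\frac14,\frac14]^2$ and of the squares which join two neighboring ones. Over the former we put $u=e^{i\phi_z}$. Over the square joining $z$ to $z'$ we put $u=\exp i\big(\phi_z+t(g-2\pi j)\big)$, where $t$ is affine and goes from $0$ to $1$. Locally $u=e^{i\theta}$ with $\theta\in H^1$. The field $v=\ab-\nabla\theta$ is well defined in $\Sigma$, $\curl v=B$, and
\begin{equation}\label{eq-uv}
\int_{\Sigma\cap(T_c\times I)}\big(|v|^2+|\psi-u|^2\big)dx\le Cp_c^2\,.
\end{equation}
Let $n_c$ be the winding number of $u$ in the ring $\Sigma\cap(T_c\times I)$.

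{\it Step 2.} Choose a smooth partition of unity $\eta_c=\eta(\cdot-c)$ with $\supp\eta_c\subset T_c$. Then $\eta_c=1$ near the hole $H_c=\{x\in S:|x_\bot-c|_\infty\le1/4\}$. In the ring, $\theta$ is $n_c$ times the polar angle about $c$, plus a single valued $H^1$ function. Extending the latter, we extend $u$ from the ring to a map $u_c=e^{i\theta_c}$ on $S\setminus H_c$. Define
$$\ab_c=\ab\quad\text{in }H_c\,,\qquad\ab_c=\nabla\theta_c+\eta_cv\quad\text{in }S\setminus H_c\,.$$
The second formula gives $\ab$ near $H_c$. Hence $B_c:=\curl\ab_c=\eta_cB+\nabla\eta_c\times v$. Now \eqref{eq-Bc} follows from \eqref{eq-uv} and Stokes' formula.

{\it Step 3.} Let $\chi_A=\sum_{c\in A}\eta_c$ and $\varphi=\overline u\psi$. We define $\Psi_A=(\psi_A,\sum_{c\in A}\ab_c)$, where
$$\psi_A=\psi\prod_{c'\in A\setminus\{c\}}u_{c'}\quad\text{in }H_c\,,\ c\in A\,,\qquad\psi_A=\big(1+\chi_A(\varphi-1)\big)\prod_{c\in A}u_c\quad\text{elsewhere.}$$
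The two formulas match near the holes, and $|\psi_A|\le1$. In $\Sigma$, this pair is gauge equivalent to $(1+\chi_A(\varphi-1),\chi_Av)$. So it is equivalent to $\Psi$ where $\chi_A=1$, and it has no energy where $\chi_A=0$. The remaining set lies in the rings around the points of $\partial A$. There the energy density is at most $C(\en+|v|^2+|\varphi-1|^2)$, and \eqref{eq-uv} gives (2).
\end{proof}

\begin{rem}\label{rem-local}
The construction is local and gauge covariant. It applies to a configuration in $\Omega$, for the points $c$ at distance more than $3$ from $\R^2\setminus L\omega$. When we apply it again to a piece $\Psi_A$, we keep the same choices in the interior of $A$. The integers $n_c$ are then unchanged at the points of $A$ at distance more than $3$ from $\partial A$.
\end{rem}

Let $\sigma_c$ be the pair of traces of $B_c$, and $\sigma_A=\sum_{c\in A}\sigma_c$. By \eqref{eq-Bc} and the divergence theorem, $|n_c|+\|\sigma_c\|_{H^{-1/2}}\le Cp_c$ and
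\begin{equation}\label{eq-test}
\big|\langle\sigma_c^\pm,\phi\rangle-2\pi n_c\phi(c)\big|+\Big|\frac1d\int_S\phi\,(B_c)_3\,dx-2\pi n_c\phi(c)\Big|\le Cp_c\sup_{T_c}|\nabla\phi|\,.
\end{equation}
Let $Z=\{c:n_c\ne0\}$. Then $p_c\ge1/C$ on $Z$, and
\begin{equation}\label{eq-Z}
\#Z\le\sum_c|n_c|\le\sum_cn_c^2\le C\,m(\Psi)\,.
\end{equation}
For $R\ge4$, \eqref{eq-test} and the Cauchy-Schwarz inequality give
\begin{equation}\label{eq-flux}
\Big|\frac1{2\pi d}\int_S\phi_0(x_\bot/R)B_3\,dx-\sum_cn_c\phi_0(c/R)\Big|^2\le C\sum_{R/2\le|c|\le3R}p_c^2\,.
\end{equation}
Thus the limit \eqref{eq-n} exists and equals $\sum_cn_c$. By \eqref{eq-Z}, $e_*>0$. A straight vortex with compactly supported energy density shows that $e_*<\infty$. The symmetry $(\psi,\ab)\mapsto(\overline\psi,-\ab)$ gives $F\ge e_*|n|$ for all states. We define the \emph{excess} and its screened version by
$$X(\Psi)=F(\Psi)-e_*n(\Psi)\ge0\,,\qquad X_s(\Psi)=F_s(\Psi)-e_*n(\Psi)\,.$$

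\begin{lem}\label{lem-kernel}
Let $r=|c-c'|$ and $s\ge1$.
\begin{enumerate}
\item Suppose that $r\ge3$ and that $|\nabla^j\Phi|\le\Phi_j$ in $T_c-T_{c'}$ for $j=1,2$. Then
$$\big|\langle\sigma_c^\pm,\Phi*\sigma_{c'}^\pm\rangle-4\pi^2n_cn_{c'}\Phi(c-c')\big|\le C\big(|n_c|p_{c'}+p_c|n_{c'}|\big)\Phi_1+Cp_cp_{c'}\Phi_2\,.$$
\item $|D_s(\sigma_c,\sigma_{c'})|\le Cp_cp_{c'}(1+r)^{-1}e^{-r/s}$ and $D^s(\sigma_c)\le Cp_c^2/s$.
\item If $A\cap Z=\emptyset$, then $D(\sigma_A)+sD^s(\sigma_A)\le C\sum_{c\in A}p_c^2$. In particular $F(\Psi)<\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), apply \eqref{eq-test} in each variable.

We have $|\widehat{\sigma_c}(k)|\le Cp_c$ for $|k|\le1$, and $\|\sigma_c\|_{H^{-1/2}}\le Cp_c$. Hence $D(\sigma_c)\le Cp_c^2$. With (1), this gives the first bound in (2). The symbol of $D^s$ has integral $2\pi/s$ and is at most $s^{-2}|k|^{-3}$. This gives the second bound.

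The kernel of $D^s$ is $\frac1{2\pi}\int_0^{1/s}e^{-t|x|}dt$. Moreover,
\begin{equation}\label{eq-exp}
|\nabla^je^{-t|x|}|\le C\big(t^2+t/|x|\big)e^{-t|x|}\qquad(j=2,3,4,\quad0<t\le1,\quad|x|\ge1/2)\,.
\end{equation}
The sum of the right side over $\Z^2\setminus\{0\}$ is bounded uniformly in $t$. So (1), (2) and Young's inequality give the bound on $D^s(\sigma_A)$ in (3). Finally, $D=D_1+D^1$.
\end{proof}

\section{A priori estimates}\label{sec-ap}
We first show that energy located far from $Z$ is wasted.

\begin{lem}\label{lem-far}
For every state and all $\rho\ge1$ and $0<\delta\le1$,
\begin{align}
\sum_{\dist(c,Z)>\rho}m_c&\le X+C\rho^{-1/5}F\,,\label{eq-far}\\
\sum_c\min(m_c,\delta)&\le X+C\delta^{1/11}F\,.\label{eq-small}
\end{align}
\end{lem}
\begin{proof}
If $Z=\emptyset$, then $X=F$ and both estimates are trivial. Otherwise, let $t$ be uniformly distributed in $[0,\rho]$, and put $A=\{c:\dist(c,Z)\le t\}$ and $\tau=\sigma-\sigma_A$. The probability that $c\in A$ and $c'\notin A$ is at most $|c-c'|/\rho$. Let $s=\rho^{2/5}$. By Lemma~\ref{lem-kernel},
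$$\EE\sum_{c\in\partial A}p_c^2\le\frac{CF}\rho\,,\qquad\EE|D_s(\sigma_A,\tau)|\le\frac{Cs^2F}{\rho}\,,\qquad D^s(\tau)\le\frac{CF}s\,.$$
We also have $D_s(\sigma_A)\le D_s(\sigma)-2D_s(\sigma_A,\tau)$. The triangle inequality for $D^s$ gives $D^s(\sigma_A)\le D^s(\sigma)+Cs^{-1/2}F$. The piece $\Psi_A$ has the same flux number $n$ as $\Psi$. Therefore,
$$e_*n\le\EE F(\Psi_A)\le F-\sum_{\dist(c,Z)>\rho}m_c+C\rho^{-1/5}F\,,$$
which is \eqref{eq-far}. By \eqref{eq-Z}, at most $C\rho^2F$ points of $\Z^2$ are within distance $\rho$ of $Z$. The choice $\rho=\delta^{-5/11}$ gives \eqref{eq-small}.
\end{proof}

Let $\mathcal T_R$ be the tessellation of $\R^2$ by a stationary isotropic Poisson line process. We normalize it so that two points at distance $r$ lie in the same cell with probability $e^{-r/R}$. Almost surely, the cells are bounded convex polygons and no line meets $\Z^2$. For a cell $Q$, we write $\Psi_Q=\Psi_{Q\cap\Z^2}$.

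The following quantity measures how much the energy is spread out at scale $r\ge1$:
$$\Pi(r)=r^{-2}\sum_K\Big(\sum_{c\in K}\sqrt{m_c}\Big)^2.$$
Here $K$ runs over the squares $r(j+[0,1)^2)$, $j\in\Z^2$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq-Pi}
\Pi(r)\le C\,m(\Psi)\,,\qquad\sum_{|c-c'|\le r'}p_cp_{c'}\le Cr'^2\,\Pi(r)\quad\text{for all }r'\ge r\,.
\end{equation}

The next proposition is the main estimate of the paper.

\begin{prop}\label{prop-main}
Let $\alpha=1/44$. For every state $\Psi$ and every $R\ge1$,
\begin{align}
\EE\sum_{Q\in\mathcal T_R}X(\Psi_Q)&\le X_R+C\big(R^{-1}F_R+R^{-\alpha}[X_R]_+\big)\,,\label{eq-a}\\
\sum_{c,c'}n_cn_{c'}e^{-|c-c'|/R}&\le C\big(F_R+R[X_R]_+\big)\,,\label{eq-b}\\
\Pi(R)&\le C\big(R^{-\alpha}F_R+[X_R]_+\big)\,.\label{eq-c}
\end{align}
\end{prop}
\begin{proof}
The flux numbers of the pieces add up to $n(\Psi)$. So we may define
$$\Err(R)=\EE\sum_{Q\in\mathcal T_R}F(\Psi_Q)-F_R=\EE\sum_{Q\in\mathcal T_R}X(\Psi_Q)-X_R\,.$$
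Put $m=m(\Psi)$, $\mathcal R=\{2^{-j}R:j=0,1,\ldots\}\cap[1,R]$ and $V(r)=r(F_r-F_{r/2})$. Comparing symbols, we find
\begin{equation}\label{eq-V}
\int r^2(1+r^2|k|^2)^{-3/2}|\widehat\sigma|^2\,dk\le CV(r)\,.
\end{equation}

{\it Step 1.} We prove that
\begin{equation}\label{eq-err}
R\Err(R)\le Cm+C\sum_{r\in\mathcal R}\Big(\Pi(r)+\sqrt{\Pi(r)V(r)}\Big)\,.
\end{equation}
A point $c$ lies on the boundary of its piece with probability at most $C/R$. By Lemma~\ref{lem-piece},
\begin{equation}\label{eq-err1}
\Err(R)\le\frac{Cm}R+\sum_{c,c'}\Big(e^{-|c-c'|/R}D(\sigma_c,\sigma_{c'})-D_R(\sigma_c,\sigma_{c'})\Big)\,.
\end{equation}
With $z=x-y$ and $\xi=(x-c)-(y-c')$, the kernel of the term $(c,c')$ is
$$\frac{e^{-|z-\xi|/R}-e^{-|z|/R}}{2\pi|z|}=\mathbf g(z)\cdot\xi+\Phi_{cc'}(z)\,,\qquad\mathbf g(z)=\frac{z\,e^{-|z|/R}}{2\pi R|z|^2}\,.$$
A computation in polar coordinates gives
$$|\widehat{\mathbf g}(k)|=\frac{1-(1+R^2|k|^2)^{-1/2}}{R|k|}\le\frac{C}{1+R|k|}\,.$$

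We start with the remainders $\Phi_{cc'}$. If $|c-c'|<3$, the whole term in \eqref{eq-err1} is $O(p_cp_{c'}/R)$ by Lemma~\ref{lem-kernel}(2). The same holds for the contribution of $\mathbf g\cdot\xi$, by the bound on $\widehat{\mathbf g}$, and so for that of $\Phi_{cc'}$. If $|c-c'|\ge3$, then Taylor's formula and \eqref{eq-exp} bound $\Phi_{cc'}$ and its first two derivatives by $CR^{-1}|c-c'|^{-2}e^{-|c-c'|/(2R)}$. By Lemma~\ref{lem-kernel}(1) and \eqref{eq-Pi}, the remainders contribute at most $CR^{-1}\big(m+\sum_{r\in\mathcal R}\Pi(r)\big)$.

Since $\mathbf g$ is odd, the terms $\mathbf g\cdot\xi$ add up to $2\sum_\pm\langle\mathbf q^\pm,\mathbf g*\sigma^\pm\rangle$, where $\mathbf q=\sum_c(x-c)\sigma_c$. The supports have bounded size and bounded overlap, so $\|\mathbf q\|^2_{H^{-1/2}}+\|\sigma\|^2_{H^{-1/2}}\le Cm$. Hence the frequencies $|k|\ge1/2$ contribute at most $Cm/R$. For $|k|<1/2$ we use
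$$|\widehat{\mathbf g}(k)|\le\frac CR\sum_{r\in\mathcal R}r\,\mathbf 1_{\{|k|\le1/r\}}\,.$$
Choose $\phi\in C_c^\infty(\R^2)$ whose Fourier transform has no zero in the closed unit disc, and let $\phi_r=r^{-2}\phi(\cdot/r)$. By \eqref{eq-test}, $|\phi_r*\mathbf q(x)|\le Cr^{-2}\sum_{|c-x|\le Cr}p_c$. So \eqref{eq-Pi} and \eqref{eq-V} give
$$\int_{|k|\le1/r}|\widehat{\mathbf q}|^2dk\le C\Pi(r)\,,\qquad r^2\int_{|k|\le1/r}|\widehat\sigma|^2dk\le CV(r)\,.$$
The Cauchy-Schwarz inequality now yields \eqref{eq-err}.

{\it Step 2.} We prove \eqref{eq-c}. Inserting $\Pi(r)\le Cm$ and $V(r)\le rF_R$ into \eqref{eq-err} gives the rough bounds
\begin{equation}\label{eq-rough}
\EE\sum_QX(\Psi_Q)\le X_R+CR^{-1/2}F_R\,,\qquad\EE\sum_QF(\Psi_Q)\le CF_R\,.
\end{equation}
We may assume that $R$ is large. Let $\delta=R^{-1/4}$. We apply \eqref{eq-small} to each piece. The numbers $m_c$ are unchanged in the interior of a piece, and the boundary points carry on average at most $Cm/R$. Therefore,
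\begin{equation}\label{eq-s1}
\sum_c\min(m_c,\delta)\le X_R+CR^{-\alpha}F_R\,.
\end{equation}

Call a square $K$ of side $R$ \emph{dense} if $m(K):=\sum_{c\in K}m_c\ge R^{3/2}$. By scaling, with probability at least $1/C$ the $2$-neighborhood of $K$ lies in a single cell $Q$ of diameter at most $CR$. Suppose that this happens for a dense $K$. Then $F(\Psi_Q)\ge R^{3/2}$. We test $\sigma_Q^+$ against a cut-off function at scale $R$, whose $\dot H^{1/2}$ norm is $O(\sqrt R)$. This gives
$$|n(\Psi_Q)|\le C\sqrt{R\,F(\Psi_Q)}\le CR^{-1/4}F(\Psi_Q)\,.$$
Hence $2X(\Psi_Q)\ge F(\Psi_Q)$, and $F(\Psi_Q)$ is at least the sum of $m(K)$ over all such squares in $Q$. By \eqref{eq-rough},
\begin{equation}\label{eq-s2}
\sum_{K\text{ dense}}m(K)\le C\big([X_R]_++R^{-1/2}F_R\big)\,.
\end{equation}
A dense square contributes at most $Cm(K)$ to $\Pi(R)$. In the other squares we use $\sqrt{m_c}\le\sqrt{\min(m_c,\delta)}+m_c/\sqrt\delta$. Such a square contributes at most
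$$C\sum_{c\in K}\min(m_c,\delta)+\frac{2m(K)^2}{\delta R^2}\le C\sum_{c\in K}\min(m_c,\delta)+2R^{-1/4}m(K)\,.$$
Together with \eqref{eq-s1} and \eqref{eq-s2}, this proves \eqref{eq-c}.

{\it Step 3.} We prove \eqref{eq-a}. Put $X_+=[X_R]_+$ and $Y=F_R+\max_{r\in\mathcal R}r[\Err(r)]_+$. Both $F_r$ and $X_r$ increase with $r$. Also $X_{r/2}\ge-\Err(r/2)$ if $r\ge2$, because every piece has non-negative excess. So, for all $r\in\mathcal R$,
$$V(r)\le rX_++2Y\,,\qquad\Pi(r)\le C(X_++r^{-\alpha}F_R)\,.$$
We insert these bounds into \eqref{eq-err}, written at each scale in $\mathcal R$, and sum the geometric series. The result is
$$Y\le C\Big(F_R+\sqrt R\,X_++\sqrt{R^{1-\alpha}X_+F_R}+\log(2R)\sqrt{X_+Y}+\sqrt{F_RY}\Big)\,.$$
Hence $Y\le C(F_R+R^{1-\alpha}X_+)$. This gives \eqref{eq-a}, and also $V(R)\le C(F_R+RX_+)$.

{\it Step 4.} We prove \eqref{eq-b}. Let $\|\cdot\|_R$ be the Hilbert norm defined by the kernel $e^{-|x|/R}$, whose symbol is $2\pi R^2(1+R^2|k|^2)^{-3/2}$. By \eqref{eq-V}, $\|\sigma^+\|_R^2\le CV(R)$. The distributions $\tau_c=\sigma_c^+-2\pi n_c\delta_c$ satisfy $\|\tau_c\|_R\le Cp_c$. For $|c-c'|\ge3$, we estimate their scalar products by \eqref{eq-test} and \eqref{eq-exp}. This gives $\|\sum_c\tau_c\|_R^2\le Cm$. So $\|\sum_cn_c\delta_c\|_R^2\le C(V(R)+m)$, and Step~3 yields \eqref{eq-b}.
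\end{proof}

\section{Energy estimates}\label{sec-est}

\subsection{States with finitely many spots}
In this subsection, constants may depend on the sequence of states under consideration.

\begin{lem}\label{lem-cut}
Consider a sequence of states $\Psi$ and of numbers $\rho\to\infty$, with $F=O(1)$ and $X=O(1/\rho)$. Suppose that $Z$ lies within bounded distance of points $x_1,\ldots,x_J$, where $J$ is fixed and $|x_i-x_j|\ge\rho$ for $i\ne j$. Then there are radii $t\in[\rho/8,\rho/4]$ such that the sets $A_j=\{c:|c-x_j|\le t\}$ satisfy $\sum_{c\in A_j}p_c=o(\rho)$ and
\begin{equation}\label{eq-cut}
F(\Psi)\ge\sum_jF(\Psi_{A_j})+4\pi\sum_{i\ne j}\frac{n(\Psi_{A_i})\,n(\Psi_{A_j})}{|x_i-x_j|}-o(1/\rho)\,.
\end{equation}
\end{lem}
\begin{proof}
Write $p=p'+p''$, where $p'$ is the restriction of $p$ to the points within distance $\sqrt\rho$ of some $x_j$. By the Cauchy-Schwarz inequality and \eqref{eq-far},
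$$\|p'\|_1\le C\sqrt\rho\,,\qquad\|p''\|_2^2\le C\rho^{-1/10}\,.$$
This gives $\sum_{A_j}p_c=o(\rho)$ for every $t$.

Let $t$ be uniformly distributed, and let $A_0$ be the complement of $A_1\cup\dots\cup A_J$. Call an ordered pair $(c,c')$ \emph{separated} if its points lie in different sets $A_j$, $0\le j\le J$. By Lemma~\ref{lem-piece}, and since $D(\sigma_{A_0})\ge0$,
$$F(\Psi)\ge\sum_{j\ge1}\Big(F(\Psi_{A_j})-C\sum_{c\in\partial A_j}p_c^2\Big)+\sum_{(c,c')\text{ separated}}D(\sigma_c,\sigma_{c'})\,.$$
The boundary terms have expectation at most $C\|p''\|_2^2/\rho$.

If a separated pair has $|c-c'|<\rho/10$, both its points are at distance at least $\rho/40$ from every $x_j$. So they lie outside $Z$, and $|D(\sigma_c,\sigma_{c'})|\le Cp''_cp''_{c'}|c-c'|^{-3}$. A given pair is separated with probability at most $C|c-c'|/\rho$. The expected sum of these absolute values is at most $C\|p''\|_2^2\,\rho^{-1}\log\rho$.

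To the other separated pairs we apply Lemma~\ref{lem-kernel}(1). The main terms $4\pi n_cn_{c'}/|c-c'|$ give the double sum in \eqref{eq-cut}, up to $O(\rho^{-2})$. The error terms add up to at most
$$C\big(\rho^{-2}\|p'\|_1+\rho^{-1}\|p''\|_2\big)\sum_c|n_c|+C\big(\rho^{-3}\|p'\|_1^2+\rho^{-1}\|p\|_2\|p''\|_2\big)=o(1/\rho)\,.$$
Hence \eqref{eq-cut} holds for a suitable $t$.
\end{proof}

\begin{prop}\label{prop-spots}
Let $\Psi^k$ be states with $F(\Psi^k)$ bounded and $X(\Psi^k)\to0$. Along a subsequence, there are $J\ge0$, numbers $\nn_1,\ldots,\nn_J\in\mathcal N$ and points $x_1^k,\ldots,x_J^k$ with diverging mutual distances, such that the following is true.
\begin{enumerate}
\item The set $Z$ of $\Psi^k$ splits into $J$ groups. The $j$-th group stays within bounded distance of $x_j^k$, and the sum of $n_c$ over it is $\nn_j$.
\item $\displaystyle X(\Psi^k)\ge\big(4\pi-o(1)\big)\sum_{i\ne j}\frac{\nn_i\nn_j}{|x_i^k-x_j^k|}$.
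\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{eq-Z}, we may extract a subsequence along which $Z$ splits into non-empty groups as in (1), with $x_j^k\in\Z^2$ and fixed sums $\nn_j\in\Z$. We may also assume that $p_{x_j^k+c}$ converges for all $j$ and $c$. The limits are square summable in $c$.

Extend the magnetic field optimally to $\R^3$, translate by $-x_j^k$ and pass to the Coulomb gauge. The potentials are then bounded in $\dot H^1(\R^3)$, and the order parameters in $H^1_{\rm loc}(\overline S)$. Let $\Psi_j$ be a weak limit. We let $k\to\infty$ and then $R\to\infty$ in \eqref{eq-flux}, and find $n(\Psi_j)=\nn_j$. Lower semicontinuity in disjoint large balls gives
$$e_*\sum_j|\nn_j|\le\sum_j\mathcal F(\Psi_j)\le\lim_kF(\Psi^k)=e_*\sum_j\nn_j\,.$$
Thus $\nn_j\ge0$ and $\mathcal F(\Psi_j)=e_*\nn_j$. Since no energy is lost in the limit, each $m_{x_j^k+c}$ converges to the corresponding energy of $\Psi_j$. As $p_c\ge1/C$ on $Z$, we get $\mathcal F(\Psi_j)>0$. So $\Psi_j$ is an optimal spot and $\nn_j\in\mathcal N$.

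Assertion (2) is trivial if $J\le1$. Otherwise, let $\rho$ be the least distance between the points $x_j^k$. The sum in (2) is comparable with $1/\rho$. It is therefore enough to consider subsequences with $X=O(1/\rho)$. For these, (2) follows from Lemma~\ref{lem-cut} and $F(\Psi_{A_j})\ge e_*\nn_j$.
\end{proof}

\subsection{The bounded plate}
In this subsection we use Theorem~\ref{thm-spot}, whose proof relies only on Propositions~\ref{prop-main} and \ref{prop-spots}. We assume that $h\to0$ and $L\ge h^{-3}$, so that $L\ge\ell^6/C$.

\begin{prop}\label{prop-ub}
$\displaystyle\Egs(h,L)\le N\Big(e_*n_*+\frac{4\pi n_*^2}\ell\big(w_\triangle+o(1)\big)\Big)$.
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem-cut} to a fixed optimal spot of flux number $n_*$, with $J=1$, $x_1=0$ and $\rho=\ell$. We obtain a state $\Psi^0=(\psi^0,\ab^0)$, with field $B^0$ and traces $\sigma^0$. Its energy density vanishes for $|x_\bot|\ge\ell/3$, and by \eqref{eq-test},
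\begin{equation}\label{eq-trial}
F(\Psi^0)\le e_*n_*+o(1/\ell)\,,\qquad\big|\langle\sigma^{0,\pm},\phi(\cdot/\ell)\rangle-2\pi n_*\phi(0)\big|\le o(1)\sup_{|x|\le1/3}|\nabla\phi|\,.
\end{equation}
The second estimate also holds for the vertical average of $B^0_3$.

Let $\Gamma=\{\lambda\in\Lambda:\ell\lambda\in L\omega\}$, so that $\#\Gamma=N+O(L/\ell)$. Put $\Theta=\sum_{\lambda\in\Gamma}\vartheta(\cdot/\ell-\lambda)$ and
$$B=\sum_{\lambda\in\Gamma}B^0(\cdot-\ell\lambda)+h(1-\Theta)\beta\quad\text{in }S\,.$$
We extend $B-h\beta$ optimally to $\R^3$ and choose an admissible $\ab$ with $\curl\ab=B$. We have $\Theta=1$ in the simply connected set $\omega'=\{x\in L\omega:\dist(x,\partial(L\omega))>C\ell\}$. Over this set, $\ab=\sum_\Gamma\ab^0(\cdot-\ell\lambda)+\nabla g$ for some function $g$. We take
$$\psi=\chi\,e^{ig}\prod_{\lambda\in\Gamma}\psi^0(\cdot-\ell\lambda)\,,\qquad\chi=\min\big(1,\dist(\cdot,\R^2\setminus\omega')\big)\,.$$

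The translated energy densities have disjoint supports. The strip along the lateral boundary costs $O(L\ell)$. By \eqref{eq-trial}, the terms of $\int_S|B-h\beta|^2$ which contain $h$ are $O(hN)$. Both errors are $o(N/\ell)$. Hence
$$\mathcal G(\psi,\ab)\le\#\Gamma\,m(\Psi^0)+\sum_{\lambda,\lambda'\in\Gamma}D(\tau_\lambda,\tau_{\lambda'})+o(N/\ell)\,,\qquad\tau_\lambda=\sigma^0(\cdot-\ell\lambda)-h\vartheta(\cdot/\ell-\lambda)\,.$$
Each $\tau_\lambda^\pm$ has mass zero, because $h\ell^2=2\pi n_*$. By \eqref{eq-trial} and scaling,
$$\ell\big(D(\tau_0,\tau_\lambda)-\mathbf 1_{\{\lambda=0\}}D(\sigma^0)\big)\longrightarrow4\pi n_*^2I_\lambda\,,$$
and the left side is bounded by $C(1+|\lambda|)^{-3}$. Dominated convergence and Lemma~\ref{lem-madelung} give
$$\mathcal G(\psi,\ab)\le\#\Gamma\,\big(F(\Psi^0)+4\pi n_*^2w_\triangle/\ell\big)+o(N/\ell)\,.$$
We conclude by the first estimate in \eqref{eq-trial}.
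\end{proof}

For the lower bound, we remove the lateral boundary and the applied field.

\begin{prop}\label{prop-red}
Suppose that $|\psi|\le1$ and that, for some $w\in\R$,
\begin{equation}\label{eq-hyp}
\mathcal G(\psi,\ab)\le N\Big(e_*n_*+\frac{4\pi n_*^2}\ell\big(w+o(1)\big)\Big)\,.
\end{equation}
Let $\mathsf d=\dist(\cdot,\R^2\setminus L\omega)$. There is a state $\Psi$ which is gauge equivalent to $(\psi,\ab)$ where $\mathsf d>3\ell^4$ and has no energy density where $\mathsf d<\ell^4/2$. It satisfies, for every fixed $M\ge1$,
\begin{equation}\label{eq-red}
n(\Psi)=n_*N+o(N/\ell)\,,\qquad X_{M\ell}(\Psi)\le\frac{4\pi n_*^2N}\ell\big(w+2\pi M+o(1)\big)\,.
\end{equation}
\end{prop}
\begin{proof}
By Remark~\ref{rem-local}, $p_c$ and $\sigma_c$ are defined for $c$ in $G_0=\{c:\mathsf d(c)>3\}$, and $\sum_{G_0}(p_c+h)^2\le CN$. Let $\tau$ be the pair of traces of $B-h\beta$ on the planes $x_3=\pm d/2$. We write
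$$\tau=\sum_{c\in G_0}\tau_c+\tau'\,,\qquad\tau_c=\sigma_c-h\eta_c\,.$$
Then $\tau'$ is supported where $\mathsf d\le5$, and $\|\tau'\|^2_{H^{-1/2}}\le CN$.

Let $t$ be uniformly distributed in $[\ell^4,2\ell^4]$. Put $G=\{c:\mathsf d(c)>t\}$, $\tau_G=\sum_{c\in G}\tau_c$ and $s=\ell^{5/4}$. As in the proof of Lemma~\ref{lem-far},
$$\EE\Big(\sum_{c\in\partial G}p_c^2+|D_s(\tau_G,\tau-\tau_G)|\Big)\le CNs^2\ell^{-4}=o(N/\ell)\,.$$
Here the contribution of $\tau'$ is smaller than $N$ times any power of $1/\ell$. We fix a $t$ for which this bound holds, and we let $\Psi$ be the piece associated with $G$. The set $\partial G$ has $O(L)$ points, and $\#G=L^2|\omega|(1+O(\ell^{-2}))$.

We first compute $n=n(\Psi)$. By \eqref{eq-test},
$$2\pi n-h\,\#G=\langle\tau^+,\chi_G\rangle+O(\sqrt{LN})\,.$$
From $\|\chi_G(\cdot+z)-\chi_G\|_2^2\le CL\min(|z|^2,|z|,L)$ we get $\|\chi_G\|^2_{\dot H^{1/2}}\le CL\log L$. Since $D(\tau)\le CN$, the right side above is $O(\sqrt{NL\log L})=o(N/\ell)$. This proves the first formula in \eqref{eq-red}.

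Let $R=M\ell$, so that $R\le s$ for small $h$. The field energy outside $S$ is at least
$$D(\tau)\ge D_s(\tau)\ge D_s(\tau_G)-o(N/\ell)\ge D_R(\tau_G)-o(N/\ell)\,.$$
Over the squares $K_c$, $c\in G$, we use $|B-h\beta|^2\ge|B|^2-2hB_3$. The integral of $B_3$ over this set is $2\pi dn+O(\sqrt{LN})=O(N)$. By Lemma~\ref{lem-piece}(2),
$$\mathcal G(\psi,\ab)\ge m(\Psi)+D_R(\sigma_G-h\chi_G)-o(N/\ell)\,.$$
The kernel of $D_R$ has integral $R$. Write its convolution with $\chi_G$ as $R\phi$. Then $|\phi-1|+|\nabla\phi|\le Ce^{-\dist(\cdot,\partial G)/(2R)}$ in $\bigcup_{c\in G}T_c$. So \eqref{eq-test} gives $\langle\sigma_G^\pm,\phi\rangle=2\pi n+O(\sqrt{NLR})=(1+o(1))\,h\,\#G$. Similarly, $\langle\chi_G,\phi\rangle=(1+o(1))\,\#G$. Adding the two faces, we obtain
$$D_R(\sigma_G-h\chi_G)=D_R(\sigma_G)-(2+o(1))h^2R\,\#G=D_R(\sigma_G)-\frac{4\pi n_*^2N}\ell\big(2\pi M+o(1)\big)\,.$$
With \eqref{eq-hyp}, this proves the second formula in \eqref{eq-red}.
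\end{proof}

\section{Proof of main theorems}\label{sec-proofs}

\begin{proof}[Proof of Theorem~\ref{thm-spot}]
We saw in Section~\ref{sec-3D} that $0<e_*<\infty$. For an optimal spot of flux number $n$, we have $X_R\le X=0$. Letting $R\to\infty$ in \eqref{eq-b} gives $n^2\le Ce_*n$. So $\mathcal N$ is finite.

Given $R\ge1$, choose a state with $n\ge1$ and $X\le n/R$. Let $n_Q=n(\Psi_Q)$ for $Q\in\mathcal T_R$. The left side of \eqref{eq-b} equals $\EE\sum_Qn_Q^2$. Proposition~\ref{prop-main} therefore gives
$$\sum_Qn_Q=n\,,\qquad\EE\sum_Qn_Q^2\le C_0n\,,\qquad\EE\sum_QX(\Psi_Q)\le C_0n/R\,,$$
with $C_0$ independent of $R$. The cells with $n_Q>2C_0$ contribute on average at most $n/2$ to the first sum. So the expected number of cells with $1\le n_Q\le2C_0$ is at least $n/(4C_0)$. In some realization, one of them has $X(\Psi_Q)\le4C_0^2/R$. We let $R\to\infty$ and apply Proposition~\ref{prop-spots} to these pieces. Their flux numbers are not zero, so $J\ge1$ and $\mathcal N\ne\emptyset$.
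\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm-energy} and \ref{thm-lattice}]
Consider a sequence with $h\to0$ and $L\ge h^{-3}$, and configurations with $|\psi|\le1$ which satisfy \eqref{eq-hyp}. We may pass to subsequences freely. Let $\Psi$ be the state of Proposition~\ref{prop-red}. From now on, $n_c$, $m_c$ and $p_c$ refer to $\Psi$. By \eqref{eq-red}, for each $M$ we have $F_{M\ell}\le2e_*n_*N$ when $h$ is small.

{\it Step 1. A stationary limit.} Let $y$ be uniformly distributed in $L\omega$, and define the random measures
$$\nu_h=\frac1{n_*}\sum_cn_c\,\delta_{(c-y)/\ell}\,,\qquad\mu_h=\sum_cm_c\,\delta_{(c-y)/\ell}\,.$$
By \eqref{eq-Z}, the expected mass of $|\nu_h|+\mu_h$ in any fixed disc is bounded. So the positive and negative parts of $\nu_h$, together with $\mu_h$, converge in law for the vague topology along a subsequence. Call the limits of $\nu_h$ and $\mu_h$ respectively $\nu$ and $\mu$. They are stationary, because $L/\ell\to\infty$.

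Let $\phi\in C_c^\infty(\R^2)$. We have $|\widehat\phi(k)|^2\le C_\phi(1+|k|^2)^{-3/2}$. Hence \eqref{eq-b} and \eqref{eq-red}, with $R=\ell$, give
$$\EE\langle\nu_h,\phi\rangle^2\le\frac{C_\phi}N\sum_{c,c'}n_cn_{c'}e^{-|c-c'|/\ell}=O(1)\,.$$
The set $Z$ is at distance at least $\ell^4/3$ from the complement of $L\omega$. So, for small $h$,
$$\EE\langle\nu_h,\phi\rangle=\frac{n(\Psi)}{n_*N}\int\phi\,.$$
By uniform integrability, $\nu$ has intensity $1$.

{\it Step 2. The energy of the limit.} Fix $M\ge1$ and a tessellation $\mathcal T_{M\ell}$ independent of $y$. Let $Q(y)$ be the cell containing $y$, and $Q_0=(Q(y)-y)/\ell$. Then $Q_0$ is independent of $y$, and it has the law of the cell of $\mathcal T_M$ containing $0$. For any non-negative numbers $a_Q$ attached to the cells, integration in $y$ gives $N\,\EE\big(a_{Q(y)}/|Q_0|\big)\le\EE\sum_Qa_Q$. Hence \eqref{eq-a}, \eqref{eq-rough} and \eqref{eq-red} yield
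\begin{equation}\label{eq-fatou}
\EE\,\frac{\ell X(\Psi_{Q(y)})}{4\pi n_*^2|Q_0|}\le w+2\pi M+\frac CM+o(1)\,,\qquad\EE\,\frac{F(\Psi_{Q(y)})}{|Q_0|}\le C\,,
\end{equation}
with $C$ independent of $M$.

In particular, the variables $\ell X(\Psi_{Q(y)})$ and $F(\Psi_{Q(y)})$ are tight. By Skorokhod's theorem we may assume, along a further subsequence, that they converge almost surely together with $Q_0$ and the measures of Step~1. The limiting cell, again denoted by $Q_0$, is independent of $(\nu,\mu)$.

For almost every realization, Proposition~\ref{prop-spots} applies to the pieces $\Psi_{Q(y)}$. Their excess is $O(1/\ell)$, so the distances between the points $x_j$ are at least of order $\ell$. By Remark~\ref{rem-local}, in the interior of $Q_0$ the measure $\nu$ is a finite sum $\sum_iq_i\delta_{z_i}$ with $n_*q_i\in\mathcal N$. Moreover,
$$\lim\frac{\ell X(\Psi_{Q(y)})}{4\pi n_*^2}\ge\sum_{i\ne j}\frac{q_iq_j}{|z_i-z_j|}\,.$$
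By \eqref{eq-far} with $\rho=\sqrt\ell$, the measure $\mu$ is carried there by the points $z_i$.

The cell $Q_0$ contains any given disc with positive probability. By independence, $\nu$ is almost surely a locally finite sum of atoms of masses $q_i\in(0,1]$ in the whole plane, and $\supp\mu\subset\supp\nu$. By stationarity and the definition of $\mathcal T_M$,
$$\EE\Big(\frac1{|Q_0|}\sum_{\substack{z_i,z_j\in Q_0\\ i\ne j}}\frac{q_iq_j}{|z_i-z_j|}\Big)=\EE\sum_{z_i\in[0,1)^2}\ \sum_{j\ne i}q_iq_j\frac{e^{-|z_i-z_j|/M}}{|z_i-z_j|}\,.$$
Fatou's lemma in \eqref{eq-fatou} now gives
\begin{equation}\label{eq-WM}
W_M(\nu)\le w+C/M\,.
\end{equation}
This holds for all $M\ge1$, since the law of $\nu$ was fixed in Step~1.

{\it Step 3. Proof of Theorem~\ref{thm-energy}.} By Proposition~\ref{prop-2D} and \eqref{eq-WM}, $w\ge w_M-C/M$. Letting $M\to\infty$, we see that \eqref{eq-hyp} is impossible if $w<w_\triangle$. Minimizers satisfy $|\psi|\le1$, so this is the lower bound in \eqref{eq-main'}. The upper bound is Proposition~\ref{prop-ub}.

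{\it Step 4. Proof of Theorem~\ref{thm-lattice}.} Now \eqref{eq-hyp} holds with $w=w_\triangle$. By \eqref{eq-WM} and Proposition~\ref{prop-2D}, $\nu$ is almost surely the counting measure of a copy of $\Lambda$. Vague convergence is uniform on the set
$$\mathcal L=\{\phi\in C_c^1(\{|x|<T\}):\|\nabla\phi\|_\infty\le1\}\,.$$
So, with probability tending to $1$, there is a copy $\Lambda_y$ of $\Lambda$ such that
$$\sup_{\phi\in\mathcal L}\Big|\langle\nu_h,\phi\rangle-\sum_{\lambda\in\Lambda_y}\phi(\lambda)\Big|\le\frac{\varepsilon}{4\pi n_*}\,,\qquad\mu_h\big(\{|x|\le T+1,\ \dist(x,\Lambda_y)\ge\varepsilon/2\}\big)\le\varepsilon\,.$$
The second inequality gives assertion (2) for $\Psi$. By \eqref{eq-test}, the field of $\Psi$ satisfies
$$\sup_{\phi\in\mathcal L}\Big|\frac1d\int_S\phi\Big(\frac{x_\bot-y}\ell\Big)B_3\,dx-2\pi n_*\langle\nu_h,\phi\rangle\Big|\le\frac C\ell\sum_{|c-y|\le T\ell+2}p_c\,.$$
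By \eqref{eq-Pi}, the mean square of the right side is at most $C_T\Pi(\ell)/N$. This tends to $0$ by \eqref{eq-c} and \eqref{eq-red}, which gives assertion (1) for $\Psi$. Finally, for all $y$ outside a set of area $O(L\ell^4)=o(L^2)$, the state $\Psi$ is gauge equivalent to $(\psi,\ab)$ over the disc $|x_\bot-y|\le T\ell$. This proves the theorem.
\end{proof}

\section{Additional estimates}\label{sec-add}
We show that, in a thick type I plate, the lattice of Theorem~\ref{thm-lattice} consists of spots with many quanta. In this section, constants depend only on $\kappa$.

\begin{prop}\label{prop-typeI}
Let $\kappa<1/\sqrt2$. There is $c>0$ such that $\min\mathcal N\ge c\sqrt d$ for all $d\ge1$.
\end{prop}
\begin{proof}
Put $b=\sqrt2\kappa<1$. Consider an optimal spot of flux number $n$, and set
$$\rho=|\psi|^2\,,\qquad P_j=\partial_j-i\ab_j\,,\qquad\mathcal J=2\IM\big(\overline{P_1\psi}\,P_2\psi\big)\,.$$
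Then $|\mathcal J|\le|(\nabla-i\ab)\psi|^2$. Let $g$ be smooth, with $g(0)=0$ and $g(1)=1$. On almost every horizontal slice of $S$,
$$\curl\Big(\frac{g(\rho)}\rho\IM\big(\overline\psi P_1\psi,\overline\psi P_2\psi\big)\Big)=g'(\rho)\mathcal J-g(\rho)B_3\,.$$
We test this identity against $\phi_0(\cdot/R)$ and let $R\to\infty$. The vector field on the left is square integrable, so its contribution tends to $0$. Since $B\in L^2$ is divergence free, the flux through the slice tends to $2\pi n$. Thus
\begin{equation}\label{eq-slice}
\int_{\R^2}\big(g'(\rho)\mathcal J+(1-g(\rho))B_3\big)dx_\bot=2\pi n\,.
\end{equation}

Let $E$ and $K$ be the integrals of $\en$ and of $|(\nabla-i\ab)\psi|^2$ over the slice. We have $b(1-\rho)B_3\le\frac{\kappa^2}2(1-\rho)^2+B_3^2$. So the choice $g(\rho)=\rho$ gives the Bogomol'nyi bound
$$E\ge2\pi bn+(1-b)K\,.$$
Next we choose $g=1$ on $[\frac12,1]$. The Sobolev inequality applied to $(1-\rho)^2$ gives $|\{\rho<1/2\}|^{1/2}\le C\sqrt{EK}$. Hence \eqref{eq-slice} implies $n\le C(K+E\sqrt K)$. If $E\le2\pi n$, it follows that $K\ge1/C$. In all cases, then, $E\ge2\pi bn+1/C$. Integration in $x_3$ yields
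\begin{equation}\label{eq-lowI}
e_*\ge2\pi bd+\frac d{Cn}\,.
\end{equation}

For an upper bound, let $k\ge1$ be an integer. Take a vertical circular cylinder of cross section $4\pi k/b$. Inside it put $\psi=0$ and $B=\frac b2\beta$. Outside it put $B=0$, let the phase of $\psi$ have gradient $\ab$, and let $|\psi|$ rise to $1$ in a layer of unit width. This state has flux number $k$. It satisfies $m\le d(2\pi bk+C\sqrt k)$ and $D(\sigma)\le Ck^{3/2}$. The choice $k=\lceil d\rceil$ gives $e_*\le2\pi bd+C\sqrt d$. Comparison with \eqref{eq-lowI} finishes the proof.
\end{proof}

\end{document}
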